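# The Plancherel measure of an algebraic homogeneous space and of a unitary branching law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a real reductive algebraic group. Let $\Pi$ be $L^2(G/H)$ for an arbitrary algebraic subgroup $H$, or the restriction to $G$ of an arbitrary irreducible unitary representation of a larger reductive algebraic group. We prove that the decomposition of $\Pi$ has the same form as Harish-Chandra's decomposition of $L^2(G)$. It consists of unitarily induced families, each with Lebesgue measure and constant multiplicity, and each $K$-type occurs in only finitely many families. This proves the discreteness conjecture of Krötz, Kuit, Opdam and Schlichtkrull for discrete series. It also proves Kobayashi's conjecture that analytic and algebraic discrete decomposability are equivalent.

## 1. Introduction

Howe and Tan [HT, §§6–7] point to two uses of their representations: decomposing $L^2$ of hyperboloids, and exhibiting restrictions that decompose discretely. For hyperboloids the spectrum consists of a unitary axis together with isolated points at integral parameters. We show that a description of this kind holds for all algebraic homogeneous spaces and all restrictions between reductive algebraic groups.

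### 1.1. Notation

An *algebraic group* means a subgroup of finite index in the real points of a linear algebraic group over $\mathbb R$. Homomorphisms are algebraic.

We fix a reductive algebraic group $G$ whose complexification $G_{\mathbb C}$ is connected. For a group such as $O(p,q)$, pass to the identity component. Realize $G\subset GL_n(\mathbb R)$ so that it is stable under transposition. Put
$$\theta X=-X^{T},\qquad \mathfrak g=\mathfrak k\oplus\mathfrak p,\qquad K=G\cap O(n),\qquad U=G_{\mathbb C}\cap U(n).$$

Let $\mathfrak a_0\subset\mathfrak p$ be maximal abelian, and let $\mathfrak a\supset\mathfrak a_0$ be maximal abelian in $i\mathfrak k\oplus\mathfrak p$. Then $\mathfrak a_{\mathbb C}$ is a $\theta$-stable Cartan subalgebra, of dimension $r$, with Weyl group $W$. The character lattice $X^*\subset\mathfrak a^*$ of $\exp\mathfrak a_{\mathbb C}$ defines a rational structure. The trace form gives a rational inner product, which we extend bilinearly.

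The symbols $\bar\lambda$, $\operatorname{Re}\lambda$ and $\operatorname{Im}\lambda$ refer to the real form $\mathfrak a^*$. Infinitesimal characters lie in $\mathfrak a^*_{\mathbb C}/W$, and those in $\mathfrak a^*/W$ are called *real*.

A **family** consists of

* a parabolic subgroup $P=M_PA_PN_P$ with $\mathfrak a_P\subset\mathfrak a_0$,
* an irreducible unitary representation $\sigma$ of $M_P$ with real infinitesimal character $\lambda_\sigma$,
* an affine subspace $\Lambda\subset\mathfrak a_P^*$, possibly a point,

such that $\operatorname{Ind}_P^G(\sigma\otimes e^{i\nu}\otimes1)$ is irreducible for almost all $\nu\in\Lambda$. Its *Lebesgue class* is the image in $\widehat G$ of the Lebesgue measure class on $\Lambda$. Its *base point* is $\lambda_\sigma+i\nu_0$, where $\nu_0$ is the point of $\Lambda$ nearest to $0$.

### 1.2. Results

Let $\mathcal C$ be the smallest class of unitary representations of algebraic groups that contains the irreducible unitary representations of reductive groups and is closed under pull-back, unitary induction and tensor product. It contains every restriction of such an irreducible representation to an algebraic subgroup. It also contains every $L^2(G/H)=\operatorname{Ind}_H^G1$ with $H$ algebraic, whether or not $H$ is reductive or unimodular.

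For $\Pi\in\mathcal C$, let $\Gamma\subset\mathbb C$ be the $\mathbb Q$-span of $1$ and the coordinates, in rational bases, of the infinitesimal characters of the irreducible representations used to build $\Pi$. For $L^2(G/H)$ we have $\Gamma=\mathbb Q$.

**Theorem A.** *Let $\Pi\in\mathcal C$ be a representation of $G$. There is a countable set of families with the following properties.*

1. *The measure class on $\widehat G$ in the irreducible decomposition of $\Pi$ is the sum of their Lebesgue classes.*
2. *The multiplicity, which may be infinite, is constant almost everywhere along each family.*
3. *Each $K$-type occurs in only finitely many of the families.*
4. *Each $\Lambda$ is parallel to a rational subspace. For some integer $N\ge1$, the base points lie in finitely many cosets of $N^{-1}X^*$ in $X^*\otimes\Gamma$.*

In particular there is no singular continuous spectrum, and no integral over an interval of complementary series can occur. We also show that the Plancherel densities of a dense space of vectors are real analytic and continue meromorphically (Propositions 3 and 6).

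**Corollary B.** *Let $H\subset G$ be any algebraic subgroup.*

*(a) The infinitesimal characters of the discrete series of $G/H$ are real and lie in one lattice $N^{-1}X^*$. Each $K$-type occurs in only finitely many inequivalent discrete series representations.*

*(b) Let $\chi$ be a unitary character of $H$ that is trivial on the unipotent radical. The infinitesimal characters of the irreducible subrepresentations of $\operatorname{Ind}_H^G\chi$ lie in finitely many cosets of a lattice.*

**Corollary C.** *Let $\widetilde G\supset G$ be a reductive algebraic group with maximal compact subgroup $\widetilde K\supset K$, and let $\pi$ be an irreducible unitary representation of $\widetilde G$.*

*(a) $\pi|_G$ is a Hilbert direct sum of irreducible representations if and only if $\pi_{\widetilde K}$ is an algebraic direct sum of irreducible $(\mathfrak g,K)$-modules.*

*(b) $\pi|_G$ is a Hilbert direct sum of irreducible representations with finite multiplicities if and only if $\pi|_K$ has finite multiplicities.*

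### 1.3. Previous results

**Homogeneous spaces.** Explicit Plancherel formulas are due to Harish-Chandra for groups, and to Delorme [D2] and van den Ban–Schlichtkrull [BS] for symmetric spaces. For real spherical spaces there is the theory of [DKKS] and [D3]. For general $H$, Benoist and Kobayashi [BK] characterized temperedness, and Harris and Oshima [HaO] determined the asymptotic support of the Plancherel measure.

Krötz, Kuit, Opdam and Schlichtkrull [KKOS] proved Corollary B(a), and a twisted version, for unimodular real spherical spaces. In their introduction they conjecture discreteness of the infinitesimal characters for all real algebraic homogeneous spaces. Corollary B proves this. Our $N$ may depend on $H$, whereas theirs depends only on $\mathfrak g$.

**Restrictions.** The "if" directions of Corollary C are due to Kobayashi [Ko1, Ko2], who conjectured the converses ([Ko2, Conjecture D]; see also [Ko3, §1.4]). Part (b) was known when $\pi$ is a discrete series representation (see [DGV], [Ko3]). Zhu and Liang [ZL] proved it assuming algebraic discrete decomposability. Kitagawa [Ki1] proved that the algebraic support of the action of the centre of $U(\mathfrak g_{\mathbb C})$ is a union of affine subspaces. This does not determine the type of the measure.

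For connected groups, Kitagawa [Ki2] has shown that $\pi_{\widetilde K}$ is algebraically discretely decomposable exactly when the wave front set of $\pi$ contains no nonzero $X\in\mathfrak g^\perp$ with $0\in\overline{G\cdot X}$. By Corollary C, this condition is necessary and sufficient for $\pi|_G$ to have no continuous spectrum.

Theorem A does not say which families occur. In particular, we do not prove the conjectured ellipticity criterion for the existence of discrete series [KKOS, HaO].

### 1.4. Method

A mean value formula expresses the Laplace transform of a spectral measure as a compact integral of a matrix coefficient (§3). It rests on Flensted-Jensen's duality [FJ], which Delorme [D1] used for Arthur's multiplier theorem.

The integrand is built from semialgebraic data. Resolution of singularities, as in [At], therefore turns the spectral measure into a sum of contour integrals of meromorphic functions (§4).

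We then shift contours, in the manner of Langlands and Heckman–Opdam [HeO]. A uniqueness argument identifies the residues with the pieces of the measure (§5). No residue has to be computed.

## 2. Tame representations

Fix a $\mathbb Q$-subspace $\Gamma\subset\mathbb C$ containing $1$. Let $Z$ be a semialgebraic set. Choose a bounded semialgebraic map $\psi:Z\to\mathbb R^k$, positive semialgebraic functions $f_1,\dots,f_l$ on $Z$, and a finite set $E\subset\Gamma$. Continuity is not required. The associated **power-log space** is the span of the functions
$$a(\psi)\prod_i f_i^{s_i}(\log f_i)^{k_i},\qquad a\in C^\infty(\mathbb R^k),\quad s_i\in E+\mathbb Z,\quad k_i\in\mathbb Z_{\ge0}.$$

The sum or product of two power-log spaces lies in a power-log space. So does the pull-back of one by a semialgebraic map. Taking $f=(1+|z|^2)^{1/2}$ and $\psi=z/f$ shows that one power-log space on $\mathbb R^k$ contains all polynomials and all of $C_c^\infty(\mathbb R^k)$. The same then holds on any algebraic group.

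Write $\|g\|=|g|+|g^{-1}|$. A unitary representation $\Pi$ of an algebraic group $H$ is **$\Gamma$-tame** if there are

* a dense subspace $\mathcal V$,
* a semialgebraic manifold $B$, possibly a point, with a positive semialgebraic density $db$,
* a single power-log space $\mathcal P$ on $H\times B$,

such that for all $v,w\in\mathcal V$ there are $\varphi\in\mathcal P$ and $C>0$ with
$$\langle\Pi(g)v,w\rangle=\int_B\varphi(g,b)\,db,\qquad\int_B|\varphi(g,b)|\,db\le C\|g\|^C.\tag{1}$$

**Lemma 1.** *Every $\Pi\in\mathcal C$ is $\Gamma$-tame, with $\Gamma$ as in §1.2. If $\Pi$ is a representation of $G$, one may take $\mathcal V$ to consist of $K$-finite vectors and to be stable under $K$ and under $\Pi(f)$ for all left $K$-finite $f\in C_c^\infty(G)$.*

*Proof.* **Irreducible representations.** Let $\pi$ be an irreducible unitary representation of a reductive group. Let $\mathcal V$ be the space of vectors that are finite under a maximal compact subgroup.

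Make a semialgebraic choice of Cartan decomposition $g=k_1cak_2$. Here $c$ lies in the split centre of the identity component, and $a$ lies in the closed negative chamber of its derived group. The simple restricted roots $z_j=a^{\alpha_j}$ identify this chamber with $(0,1]^l$.

A matrix coefficient is a finite sum of products of three factors: a polynomial in $k_1,k_2$, a character of $c$, and a function $\langle\pi(a)v,w\rangle$. Only finitely many characters of $c$ occur, and their exponents lie in $\Gamma$.

For the last factor we use the convergent expansions along the walls ([CaM, §§5–6]; see also [Kn, Ch. VIII]). They say that near each $z^0\in[0,1]^l$, the function $\langle\pi(a)v,w\rangle$ is a finite sum of terms
$$h(z)\prod_{j:\,z_j^0=0}z_j^{s_j}(\log z_j)^{k_j},$$
with $h$ holomorphic near $z^0$. Modulo $\mathbb Z$, the $s_j$ lie in a finite set independent of $v,w$. This set consists of coordinates of the restrictions of Weyl conjugates of the infinitesimal character, shifted by $\rho$, so it lies in $\Gamma$. A smooth partition of unity on $[0,1]^l$ now gives (1), with $B$ a point.

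**Pull-backs and tensor products.** These preserve tameness by the remarks on power-log spaces.

**Induction.** Let $\sigma$ be a tame representation of $H\subset H'$. The representation $\Pi=\operatorname{Ind}_H^{H'}\sigma$ has a total set of vectors $F_{f,\xi}$, with $f\in C_c^\infty(H')$ and $\xi\in\mathcal V_\sigma$, satisfying
$$\langle\Pi(g)F_{f,\xi},F_{f',\xi'}\rangle=\int_{H'}\int_H f(g^{-1}xh)\,\overline{f'(x)}\,\delta(h)^{1/2}\langle\sigma(h)\xi,\xi'\rangle\,dh\,dx$$
(see [Fo, Ch. 6]). Here $\delta$ is the quotient of the modular functions. Both $\delta$ and the Haar densities are semialgebraic. So this has the form (1), with $B=H'\times H\times B_\sigma$.

On the support of the integrand, $x$ stays in a compact set and $\|h\|\le C\|g\|$. Norm balls in $H$ have polynomial volume growth, so the bound in (1) holds.

**The last assertion.** Replace $\mathcal V$ by the span of the vectors $\Pi(f)v$, with $v\in\mathcal V$ and $f\in C_c^\infty(G)$ left $K$-finite. Replace $B$ by $G\times G\times B$. ∎

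## 3. A mean value formula

Let $z\mapsto z^*$ be the adjoint on $U(\mathfrak g_{\mathbb C})$ defined by $\mathfrak g$. It differs by $\theta$ from the adjoint defined by the compact form. So the infinitesimal character $\chi_\lambda$ satisfies $\chi_\lambda(z^*)=\overline{\chi_{\theta\bar\lambda}(z)}$. Hence the infinitesimal characters of irreducible unitary representations lie in the closed $W$-stable set
$$\Sigma=\{\lambda\in\mathfrak a^*_{\mathbb C}:\theta\bar\lambda\in W\lambda\}.$$
Put $\Sigma_R=\{\lambda\in\Sigma:|\operatorname{Re}\lambda|\le R\}$.

Let $\Pi=\int^\oplus\Pi_\tau\,d\tau$ be the decomposition of a unitary representation of $G$ over $\widehat G$. Push $\langle v_\tau,w_\tau\rangle\,d\tau$ forward to $\Sigma/W$ by the infinitesimal character. Let $\mu_{v,w}$ be the $W$-invariant lift of this measure to $\Sigma$, and put $\mu_v=\mu_{v,v}$.

Our test functions form the algebra $\mathcal F$ spanned by
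$$p(\lambda)\,e^{c\langle\lambda,\lambda\rangle+\lambda(b)},\qquad p\text{ a polynomial},\quad c>0,\quad b\in\mathfrak a_{\mathbb C}.$$
They have Gaussian decay wherever $\operatorname{Re}\lambda$ is bounded. For $F\in\mathcal F$, with suitably normalized measures,
$$F^\vee(t):=\int_{\xi+i\mathfrak a^*}F(\lambda)e^{-\lambda(t)}d\lambda,\qquad F(\lambda)=\int_{\mathfrak a}F^\vee(t)e^{\lambda(t)}dt.$$
The function $F^\vee$ does not depend on $\xi\in\mathfrak a^*$, and it has Gaussian decay on $\mathfrak a$.

Put $\varpi(\lambda)=\prod_{\alpha>0}\langle\lambda,\alpha\rangle$ and $\Delta(t)=\sum_{w\in W}\varepsilon(w)e^{w\rho(t)}$, using the roots of $\mathfrak a_{\mathbb C}$. Define
$$S_\lambda(t)=\frac{\varpi(\rho)}{\varpi(\lambda)}\cdot\frac{\sum_w\varepsilon(w)e^{w\lambda(t)}}{\Delta(t)}.$$
This function is analytic on $\mathfrak a_{\mathbb C}^*\times\mathfrak a$. Its Taylor coefficients at $t=0$ are polynomials in $\lambda$.

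By Mostow's decomposition theorem [Mo], the map
$$\exp(i\mathfrak k)\times\exp\mathfrak p\to\exp(i\mathfrak k\oplus\mathfrak p),\qquad(y,x)\mapsto s=yxy,$$
is an analytic diffeomorphism. It is semialgebraic, since each of the three sets consists of the positive definite elements of a real algebraic group. In the nonpositively curved space of positive definite matrices, $y^2$ is the point of $\exp(i\mathfrak k)$ nearest to $s$. Hence $2|\log y|\le|\log s|$.

For a $K$-finite vector $v$ and $y=e^Y$ with $Y\in i\mathfrak k$, define $y\cdot v=e^{d\Pi(Y)}v$ in the finite-dimensional span of $\Pi(K)v$. Set
$$I_v(t)=\int_U\langle\Pi(x)(y\cdot v),\,y\cdot v\rangle\,du,\qquad\text{where }ue^tu^{-1}=yxy,$$
and $du$ has total mass one. Then
$$|I_v(t)|\le e^{C|t|}\|v\|^2,\tag{2}$$
where $C$ depends only on the $K$-types of $v$.

**Proposition 2.** *Let $v$ be a $K$-finite vector in a unitary representation of $G$. Then $\mu_v$ is carried by $\Sigma_R$, where $R$ depends only on the $K$-types of $v$. For all $F\in\mathcal F$,*
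$$|W|\,\varpi(\rho)\int F\,d\mu_v=\int_{\mathfrak a}(\varpi F)^\vee(t)\,\Delta(t)\,I_v(t)\,dt.\tag{3}$$

*Proof.* First let $\Pi$ be irreducible, with infinitesimal character $\lambda$. We claim that
$$I_v(t)=S_\lambda(t)\|v\|^2.\tag{4}$$
The $K$-finite vectors of $\Pi$ are analytic. So both sides are analytic in $t$, and it suffices to treat small $t$.

The function $f(g)=\langle\Pi(g)v,v\rangle$ extends holomorphically to a neighbourhood of $1$ in $G_{\mathbb C}$, with $f(e^Z)=\sum_k\langle Z^kv,v\rangle/k!$. For small $Y_1,Y_2\in\mathfrak k_{\mathbb C}$ and $x\in G$ near $1$,
$$f(e^{Y_1}xe^{Y_2})=\langle\Pi(x)e^{d\Pi(Y_2)}v,\ e^{-d\Pi(\bar Y_1)}v\rangle.$$
Indeed, both sides are holomorphic in $Y_1,Y_2$, and they agree for $Y_1,Y_2\in\mathfrak k$. Taking $Y_1=Y_2\in i\mathfrak k$ gives
$$I_v(t)=\int_Uf(ue^tu^{-1})\,du=\sum_k\frac{\langle z_k(t)v,v\rangle}{k!},\qquad z_k(t)=\int_U(\operatorname{Ad}(u)t)^k\,du.$$

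The element $z_k(t)$ is central in $U(\mathfrak g_{\mathbb C})$. It acts by the scalar $\chi_\lambda(z_k(t))$, which is polynomial in $\lambda$. In an irreducible finite-dimensional representation, this scalar is the normalized trace of $t^k$. By Weyl's character and dimension formulas, $\chi_\lambda(z_k(t))/k!$ is then the term of degree $k$ in $S_\lambda(t)$. Such $\lambda$ are Zariski dense, so the same holds for all $\lambda$. This proves (4).

If $v\ne0$, then (2) and (4) give $\Delta S_\lambda=O(e^{R|t|})$ with $R=C+|\rho|$. We also have $\varpi(\partial)(\Delta S_\lambda)=\varpi(\rho)\sum_we^{w\lambda}$. Choose $h\in C_c^\infty(\mathfrak a)$ such that convolution with $h$ fixes $e^\lambda$ and kills every $e^{w\lambda}$ with $w\lambda\neq\lambda$. Convolving $\Delta S_\lambda$ with $\varpi(\partial)h$ shows that $e^{\lambda(t)}=O(e^{R|t|})$. Thus $|\operatorname{Re}\lambda|\le R$.

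For general $\Pi$, disintegrate $v$. We find that $\mu_v$ is carried by $\Sigma_R$ and that $I_v(t)=\int S_\lambda(t)\,d\mu_v(\lambda)$. Moreover $|S_\lambda(t)|\le e^{C|t|}$ for $\mu_v$-almost all $\lambda$. Finally,
$$\int_{\mathfrak a}(\varpi F)^\vee\,\Delta\,S_\lambda\,dt=\varpi(\rho)\sum_wF(w\lambda).$$
Fubini's theorem gives (3). ∎

## 4. Spectral measures are sums of contour integrals

An **arrangement** is a $W$-stable set of hyperplanes in $\mathfrak a_{\mathbb C}^*$ of the form
$$\{\lambda:\lambda(m)=s+k\},\qquad k\in\mathbb Z,$$
where $(m,s)$ runs over a finite set, $m\in\mathfrak a$ is rational and nonzero, and $s\in\Gamma$. A **flat** is a nonempty intersection of these hyperplanes. The whole space counts as a flat.

Each flat has a unique expression $L=\lambda_L+(V_L)_{\mathbb C}$, with $V_L\subset\mathfrak a^*$ a rational subspace and $\lambda_L\perp V_L$. Its **unitary axis** is
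$$L^u=\lambda_L+iV_L.$$
We note two facts.

* **(F1)** For each $R$, only finitely many flats have $|\operatorname{Re}\lambda_L|\le R$. This is because only finitely many of the hyperplanes meet $\{|\operatorname{Re}\lambda|\le R\}$.
* **(F2)** The points $\lambda_L$ lie in finitely many cosets of some $N^{-1}X^*$ in $X^*\otimes\Gamma$. Indeed, $\lambda_L$ is the unique solution of a system $\lambda\perp V_L$, $\lambda(m_i)=s_i+k_i$. The coefficients are rational, and the $(m_i,s_i)$ come from a finite list.

Let $\mathcal M(L)$ be the space of meromorphic functions $\Phi$ on $L$ with the following property. For each $R$ there is a product $q$ of affine functions on $L$, each having a flat as its zero set, such that $q\Phi$ is holomorphic and polynomially bounded on $L\cap\{|\operatorname{Re}\lambda|<R\}$. By Cauchy's estimates, $\mathcal M(L)$ is closed under differentiation.

A **regular contour** in $L$ is a set $\lambda_0+iV_L\subset L$ that meets no smaller flat. Let $\mathcal T_d$ be the span of the functionals on $\mathcal F$ of the form
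$$F\mapsto\int_{C}(DF)(\lambda)\,\Phi(\lambda)\,d\lambda.\tag{5}$$
Here $C$ is a regular contour in a flat $L$ of dimension at most $d$, $\Phi\in\mathcal M(L)$, and $D$ is a holomorphic differential operator with constant coefficients on $\mathfrak a_{\mathbb C}^*$. Put $\mathcal T_{-1}=0$.

**Proposition 3.** *Let $\Pi$ be a representation of $G$ in $\mathcal C$, with $\mathcal V$ as in Lemma 1. There is one arrangement such that $\mu_v\in\mathcal T_r$ for every $v\in\mathcal V$.*

We use the following rectilinearization theorem. It is the case without parameters of [ClM, Theorem 1.5].

> Let finitely many positive semialgebraic functions be given on a semialgebraic set $Z\subset\mathbb R^k$. Up to a null set, $Z$ is a finite disjoint union of images, under analytic isomorphisms, of sets $Q=Q'\times(0,1)^e$, where $Q'\subset\mathbb R^{k-e}$ is bounded and open. On each $Q$, the pull-back of each given function and the absolute Jacobian have the form $\eta_1^{a_1}\cdots\eta_e^{a_e}\,u(\eta',\eta)$. Here $a_j\in\mathbb Q$, and $u$ is positive and analytic near $\overline Q$.

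*Proof of Proposition 3.* **Step 1: monomial form.** Write $y\cdot v=\sum_jc_j(y)v_j$, where the $v_j\in\mathcal V$ form a basis of the span of $\Pi(K)v$. The $c_j$ are polynomials in the entries of $y$. Inserting (1), the right side of (3) becomes
$$\int_Z(\varpi F)^\vee(t(z))\,\omega(z)\,dz,\qquad Z=\exp\mathfrak a\times U\times B.$$
Here $dz$ is a semialgebraic density, and $\omega$ lies in a power-log space that does not depend on $v$. Since $\|x\|$ and $\|y\|$ are $O(e^{C|t|})$, we have
$$\int_Ze^{-C|t|}|\omega|\,dz<\infty\quad\text{for some }C=C(v).\tag{6}$$

Let $\chi_1,\dots,\chi_r$ be a basis of $X^*$. The functions $e^{\chi_i(t)}$ are semialgebraic on $Z$. Up to a null set, divide $Z$ into finitely many semialgebraic charts on which each $\chi_i(t)$ has a constant sign $\epsilon_i$.

In each chart, rectilinearize the density, the functions $e^{\chi_i(t)}$, and the data $f_i,\psi$ of the power-log space. Before doing so, add constants to the components of $\psi$ to make them at least $1$. They are then bounded above and below, so their exponents $a_j$ vanish. None of these choices depends on $v$.

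On each resulting piece $Q$ we have
$$t=-\sum_{j=1}^em_j\log\eta_j+b(\eta',\eta),$$
with $m_j\in\mathfrak a$ rational, and $b$ an $\mathfrak a$-valued function analytic near $\overline Q$. The density $\omega\,dz$ is a finite sum of terms
$$a(\eta',\eta)\prod_j\eta_j^{s_j-1}(\log\eta_j)^{k_j}\,d\eta'\,d\eta,$$
with $a$ smooth near $\overline Q$. The $s_j$ lie in $E'+N^{-1}\mathbb Z$, for a finite set $E'\subset\Gamma$ and an integer $N$ that do not depend on $v$.

Choose an arrangement containing every hyperplane $\lambda(m_j)+s=0$, for all pieces $Q$, all $m_j\ne0$ and all $s\in E'+N^{-1}\mathbb Z$.

**Step 2: meromorphic continuation.** Fix $Q$ and put
$$\Phi_Q(\lambda)=\int_Qe^{-\lambda(t)}\,\omega\,dz.$$
Write $\lambda=\sum\lambda_i\chi_i$. By (6), this integral converges absolutely on the open set $\Omega$ where all $\epsilon_i\operatorname{Re}\lambda_i$ are sufficiently large. We claim that it continues to an element of $\mathcal M(\mathfrak a_{\mathbb C}^*)$.

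The individual terms of $\omega$ need not be integrable, so we insert a factor $(\eta_1\cdots\eta_e)^\zeta$. For large $\operatorname{Re}\zeta$, the integral is a finite sum of terms
$$J(\lambda,\zeta)=\int_Q e^{-\lambda(b)}\,a\,\prod_j\eta_j^{\lambda(m_j)+s_j+\zeta-1}(\log\eta_j)^{k_j}\,d\eta'\,d\eta.$$
In each variable $\eta_j$, apply repeatedly the identity
$$\int_0^1\eta^{s-1}h\,d\eta=\frac1s\Big(h(1)-\int_0^1\eta^{s}h'\,d\eta\Big)$$
and its derivatives in $s$. For any $R$, this writes $J$ on $\{|\operatorname{Re}\lambda|<R,\ \operatorname{Re}\zeta>-1\}$ as a holomorphic function divided by a product of factors
$$\lambda(m_j)+s_j+k+\zeta,\qquad k\in\mathbb Z.$$
For $|\zeta|\le\frac12$ the numerator is polynomially bounded in $\lambda$, because every $\eta$-derivative of $e^{-\lambda(b)}a$ is.

For $\lambda\in\Omega$, the sum of the $J$ equals the modified integral whenever $\operatorname{Re}\zeta>0$, by analytic continuation. By dominated convergence it tends to $\Phi_Q(\lambda)$ as $\zeta\downarrow0$. So $\Phi_Q(\lambda)$ is the sum of the constant Laurent coefficients of the $J(\lambda,\cdot)$ at $\zeta=0$.

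Off the arrangement, each such coefficient is a polynomially bounded holomorphic function divided by a product of factors $\lambda(m_j)+s_j+k$ with $m_j\neq0$. This proves the claim.

**Step 3: conclusion.** Choose a regular contour $C\subset\Omega$. By Fubini's theorem,
$$\int_Q(\varpi F)^\vee(t)\,\omega\,dz=\int_CF(\lambda)\,\varpi(\lambda)\,\Phi_Q(\lambda)\,d\lambda.$$
Sum over $Q$ and use (3). ∎

## 5. Measures that are sums of contour integrals

**Lemma 4.** *A complex measure of polynomial growth on $\Sigma_R$ that annihilates $\mathcal F$ is zero.*

*Proof.* After multiplying by $e^{\langle\lambda,\lambda\rangle}$ we may assume that the measure is finite. It then suffices to show that $\mathcal F$ is dense in $C_0(\Sigma_R)$.

For $F\in\mathcal F^W$, the function $\overline{F(\theta\bar\lambda)}$ lies in $\mathcal F^W$ and equals $\overline F$ on $\Sigma$. The algebra $\mathcal F^W$ also separates $W$-orbits and has no common zero. By the Stone–Weierstrass theorem it is dense in $C_0(\Sigma_R/W)$. Thus the closure of $\mathcal F$ is a module over $C_0(\Sigma_R/W)$.

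Any $h\in C_c(\Sigma_R)$ agrees with some element of $\mathcal F$ on a given $W$-orbit, since the orbit is finite. Gluing these elements with a sufficiently fine $W$-invariant partition of unity approximates $h$ uniformly. ∎

**Lemma 5.** *If $\dim L=d$, changing the regular contour in (5) changes the functional by an element of $\mathcal T_{d-1}$.*

*Proof.* The real parts of the flats of codimension one in $L$ form a locally finite set of walls in $\operatorname{Re}L$. Move the contour so that its real part crosses one wall at a time. The Gaussian decay of $F$ justifies the use of Cauchy's theorem.

Finitely many parallel flats $L'$ lie over each wall. Let $z$ be a coordinate on $L$ transverse to the wall. The residue along $L'$ is a finite sum of terms
$$\int_{C'}(\partial_z^kDF)\,\Phi_k\,d\lambda,$$
where $C'$ is a regular contour in $L'$, and $\Phi_k$ is a constant multiple of a Laurent coefficient of $\Phi$ along $L'$. Writing $\Phi=(q\Phi)/q$ and using Cauchy's estimates shows that $\Phi_k\in\mathcal M(L')$. ∎

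**Proposition 6.** *Let $\mu$ be a finite complex measure on $\Sigma_R$ that belongs to $\mathcal T_d$ as a functional on $\mathcal F$. Then $\mu$ is a finite sum*
$$\mu=\sum_L\Phi_L\,d\lambda|_{L^u}$$
*over flats with $L^u\subset\Sigma_R$. Each $\Phi_L\in\mathcal M(L)$ is holomorphic near $L^u$ and integrable on $L^u$.*

*Proof.* We use induction on $d$. The case $d=-1$ is Lemma 4.

By Lemma 5 and integration by parts, we can write $\mu=\sum_LT_L+T'$. Here $T'\in\mathcal T_{d-1}$, the sum is over finitely many distinct flats of dimension $d$, and
$$T_L(F)=\sum_\alpha\int_{C_L}(\partial^\alpha F)\,\Phi_{L,\alpha}\,d\lambda.$$
The derivatives $\partial^\alpha$ are taken in affine coordinates $\ell_1,\dots,\ell_{r-d}$ normal to $L$ and vanishing on $L$. Put $\Phi_L=\Phi_{L,0}$.

Fix $L$. Choose a polynomial $p$, not identically zero on $L$, with two properties:

* $p$ vanishes to sufficiently high order on the flats occurring in $T'$ and in the other $T_{L'}$;
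* $p\Phi_L$ is holomorphic and polynomially bounded on a set $L\cap\{|\operatorname{Re}\lambda|<R_1\}$ that contains $C_L$ and $L^u$.

A product of affine functions will do, since none of those other flats contains $L$. Then $\mu(pF)=T_L(pF)$ for all $F\in\mathcal F$.

**Step 1: there are no normal derivatives.** For large $k$, the measure $\ell_i^kp\mu$ annihilates $\mathcal F$. By Lemma 4 it vanishes. Hence $p\mu$ is carried by $L$.

Suppose that $\Phi_{L,\alpha}\ne0$ for some $\alpha\ne0$, and take such an $\alpha$ with $|\alpha|$ maximal. Then
$$0=\mu(\ell^\alpha pF)=\alpha!\int_{C_L}F\,p\,\Phi_{L,\alpha}\,d\lambda\qquad(F\in\mathcal F).$$
Taking Gaussians $F$ that concentrate at a point of $C_L$ gives $p\Phi_{L,\alpha}=0$, a contradiction. So only $\alpha=0$ occurs. Moving the contour, we obtain
$$\int_{L\cap\Sigma_R}F\,p\,d\mu=\int_{L^u}F\,p\,\Phi_L\,d\lambda\qquad(F\in\mathcal F).\tag{7}$$

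**Step 2: if $L^u\not\subset\Sigma$, then $\Phi_L=0$.** The set $L\cap\Sigma$ is the union, over the orthogonal maps $A\in W\theta$, of the sets
$$L_A=\{\lambda\in L:\ A\operatorname{Re}\lambda=\operatorname{Re}\lambda,\ \ A\operatorname{Im}\lambda=-\operatorname{Im}\lambda\}.$$
Suppose that $\operatorname{Im}L_A=\operatorname{Im}L$ for some $A$. Then $A=-1$ on $V_L$, so every $A$-fixed vector is orthogonal to $V_L$. Hence $\operatorname{Re}\lambda=\operatorname{Re}\lambda_L$ on $L_A$, and $L_A=L^u$. This contradicts $L^u\not\subset\Sigma$.

Therefore $\operatorname{Im}(L\cap\Sigma)$ is a finite union of proper affine subspaces of $\operatorname{Im}L$. When $d=0$ it is empty.

It follows that there is a nonempty open set of points $\lambda_0\in L^u$ for which $\operatorname{Im}\lambda_0$ has distance greater than $R+|\operatorname{Re}\lambda_L|+1$ from $\operatorname{Im}(L\cap\Sigma)$. For such a point put
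$$F_c(\lambda)=c^{d/2}e^{c\langle\lambda-\lambda_0,\lambda-\lambda_0\rangle},\qquad\text{so that}\quad|F_c(\lambda)|=c^{d/2}e^{c(|\operatorname{Re}(\lambda-\lambda_0)|^2-|\operatorname{Im}(\lambda-\lambda_0)|^2)}.$$
As $c\to\infty$, the function $pF_c$ tends to zero uniformly on $L\cap\Sigma_R$. On $L^u$, the functions $F_c$ form a constant multiple of an approximate identity at $\lambda_0$. So (7) gives $(p\Phi_L)(\lambda_0)=0$. This holds on an open subset of the real form $L^u$ of $L$, so $\Phi_L=0$.

**Step 3: the case $L^u\subset\Sigma$.** Apply Lemma 4 to (7), with a larger $R$ if necessary. It gives an equality of measures
$$p\mu=p\,\Phi_L\,d\lambda|_{L^u}.$$
Since $\mu$ is finite and $p\ne0$ almost everywhere on $L^u$, the function $\Phi_L$ is integrable on $L^u$. If $\Phi_L\neq0$, the equality also forces $L^u\subset\Sigma_R$.

Let $L'=\{\ell=0\}$ be a flat of codimension one in $L$ that meets $L^u$. The direction of $L'$ is defined over $\mathbb R$, so $L'\cap L^u$ is a real hyperplane of $L^u$ and a real form of $L'$. If $\Phi_L$ had a pole along $L'$, then $|\Phi_L|\ge\mathrm{const}\cdot|\ell|^{-1}$ near a generic point of this hyperplane. This would contradict integrability.

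So all such factors $\ell$ cancel from the denominator of $\Phi_L$. By Cauchy's estimates, $\Phi_L$ is holomorphic and polynomially bounded on a tube around $L^u$ in $L$. We may therefore move $L^u$ to a nearby regular contour. Lemma 5 then gives
$$T_L-\Phi_L\,d\lambda|_{L^u}\in\mathcal T_{d-1}.$$

**Conclusion.** The difference $\mu-\sum_L\Phi_L\,d\lambda|_{L^u}$ is a finite measure on $\Sigma_R$ that lies in $\mathcal T_{d-1}$. Apply the induction hypothesis. ∎

## 6. Proof of Theorem A

Take $\mathcal V$ from Lemma 1 and the arrangement from Proposition 3. By Propositions 2, 3 and 6 and polarization,
$$\mu_{v,w}=\sum_L\Phi_L^{v,w}\,d\lambda|_{L^u}\qquad(v,w\in\mathcal V).\tag{8}$$
The sum is finite, and each $\Phi_L^{v,w}$ is real analytic on $L^u$.

**Decomposition by flats.** Let $L^\circ$ be the set of points of $L^u$ that lie on no smaller flat. The sets $L^\circ$ are pairwise disjoint, and $L^\circ$ has full measure in $L^u$. Let $W_L$ be the stabilizer of $L$ in $W$. Since $\mathcal V$ is dense, (8) gives
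$$\Pi\cong\bigoplus_{L\bmod W}\ \int^\oplus_{L^\circ/W_L}\mathcal H_\lambda\,d\lambda.$$
Here $\mathcal H_\lambda$ is a unitary representation, possibly zero, with infinitesimal character $\lambda$. With suitably normalized measures,
$$\langle v(\lambda),w(\lambda)\rangle=\Phi_L^{v,w}(\lambda)\quad\text{for almost all }\lambda\in L^u.\tag{9}$$

**The candidate families.** Fix $L$. We use two standard theorems.

* Only finitely many irreducible unitary representations have a given infinitesimal character (Harish-Chandra).
* Every irreducible unitary representation of $G$ has the form $\operatorname{Ind}_P^G(\sigma\otimes e^{i\nu}\otimes1)$, where $P$ is standard, $\sigma$ is irreducible unitary with real infinitesimal character, and $\nu\in\mathfrak a_P^*$ (reduction to real infinitesimal character, [Kn, Theorem 16.10]).

If such a representation has infinitesimal character $\lambda\in L^u$, then for some $w\in W$,
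$$\lambda_\sigma=w\operatorname{Re}\lambda_L,\qquad\nu=w\operatorname{Im}\lambda.$$
So only finitely many triples $(P,\sigma,w)$ arise from $L$. Discard those with $w\operatorname{Im}L\not\subset\mathfrak a_P^*$, since they concern only a null set of $\lambda$. The remaining triples give representations
$$\pi_j(\lambda)=\operatorname{Ind}_{P_j}^G(\sigma_j\otimes e^{iw_j\operatorname{Im}\lambda}\otimes1),\qquad\lambda\in L^u.$$
In the compact picture, the action of $K$ does not depend on $\lambda$. The matrix entries of $\pi_j(\lambda)(f)$ are real analytic in $\lambda$ for every $f\in C_c^\infty(G)$.

For a finite set $S$ of $K$-types, let $e_S$ be the corresponding idempotent. Let $E_j^S$ be its finite-dimensional image in $\pi_j(\lambda)$. By Burnside's theorem, a given collection of the $\pi_j(\lambda)$ consists of pairwise inequivalent irreducible representations exactly when the map
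$$e_S*C_c^\infty(G)*e_S\longrightarrow\bigoplus_j\operatorname{End}E_j^S\tag{10}$$
is onto for every $S$. By analyticity, this holds either for no $\lambda$ or for almost all $\lambda$.

Apply this first to single indices and then to pairs. Discard the $\pi_j$ that are always reducible, and discard repetitions. For almost all $\lambda$, the remaining $\pi_1(\lambda),\dots,\pi_k(\lambda)$ list the irreducible unitary representations with infinitesimal character $\lambda$, without repetition. Hence
$$\mathcal H_\lambda\cong\bigoplus_jn_j(\lambda)\,\pi_j(\lambda).$$

**The multiplicities are constant.** Choose $S$ so that all $E_j^S$ are nonzero. Choose finitely many functions $f_a$ whose images under (10) form a basis for one $\lambda$, and hence for almost all $\lambda$.

Fix $j$. By Cramer's rule there are real analytic functions $c_a(\lambda)$ such that, for almost all $\lambda$, the element
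$$f_\lambda=\sum_ac_a(\lambda)f_a$$
acts with rank one in $\pi_j(\lambda)$ and by zero in the other $\pi_{j'}(\lambda)$. Thus $n_j(\lambda)$ is the rank of $f_\lambda$ on $\mathcal H_\lambda$.

Let $v_1,v_2,\ldots\in\mathcal V$ be a dense sequence. For almost all $\lambda$, the vectors $v_i(\lambda)$ are total in $\mathcal H_\lambda$. So $n_j(\lambda)$ is the rank of the Gram matrix of the vectors $f_\lambda v_i(\lambda)$. By (9), its entries are almost everywhere equal to
$$\sum_{a,b}c_a(\lambda)\,\overline{c_b(\lambda)}\ \Phi_L^{\Pi(f_a)v_i,\ \Pi(f_b)v_{i'}}(\lambda).$$
These functions are real analytic on the connected set $L^u$. Each of the countably many minors therefore vanishes either identically or only on a null set. So $n_j(\lambda)$ is almost everywhere equal to a constant $n_j\in\{0,1,\dots,\infty\}$.

**Conclusion.** Take the families $(P_j,\sigma_j,w_j\operatorname{Im}L)$ with $n_j>0$, for all $L$ modulo $W$. We have proved assertions 1 and 2 for these families.

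Suppose that a given $K$-type occurs in a family attached to $L$. Proposition 2, applied to an irreducible member of the family, gives $|\operatorname{Re}\lambda_L|\le R$, where $R$ depends only on the $K$-type. By (F1) there are finitely many such $L$, and each carries finitely many families. This proves assertion 3.

The family $(P_j,\sigma_j,w_j\operatorname{Im}L)$ has direction $w_jV_L$ and base point $w_j\lambda_L=\lambda_{w_jL}$. So assertion 4 follows from (F2). ∎

## 7. Proofs of the corollaries

The Lebesgue class of a family of positive dimension has no atoms. So the irreducible subrepresentations of $\Pi$ are exactly the families in Theorem A that consist of one point. The infinitesimal character of such a representation is the base point of its family.

**Proof of Corollary B.** The trivial representation of $H$ is pulled back from the trivial group. Hence $L^2(G/H)\in\mathcal C$, with $\Gamma=\mathbb Q$. Finitely many cosets of a lattice in $X^*\otimes\mathbb Q$ lie in a single lattice $N^{-1}X^*\subset\mathfrak a^*$. Part (a) now follows from assertions 3 and 4 of Theorem A.

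In part (b), the character $\chi$ is pulled back from the reductive quotient of $H$. So $\operatorname{Ind}_H^G\chi\in\mathcal C$, and assertion 4 applies. ∎

**Proof of Corollary C.** The "if" directions are in [Ko1, Ko2]. Conversely, suppose that
$$\pi|_G\cong\widehat{\bigoplus}_\tau\ \tau\,\widehat\otimes\,M_\tau,$$
where the $\tau$ are pairwise inequivalent irreducible representations and the $M_\tau$ are nonzero Hilbert spaces. By assertion 3 of Theorem A, a given $K$-type $\delta$ occurs in only finitely many of them, say $\tau_1,\dots,\tau_k$. The $\delta$-isotypic subspace of $\pi$ is therefore
$$\pi(\delta)=\bigoplus_{i=1}^k\tau_i(\delta)\otimes M_{\tau_i},\qquad\dim\tau_i(\delta)<\infty.\tag{11}$$
If all the $M_\tau$ are finite-dimensional, then so is $\pi(\delta)$. This proves (b).

In general, (11) shows that each $K$-finite vector lies in a finite sum of irreducible closed $G$-subspaces. It therefore generates a finite direct sum of irreducible $(\mathfrak g,K)$-modules. Every vector of $\pi_{\widetilde K}$ is $K$-finite. So $\pi_{\widetilde K}$ is a sum, and hence a direct sum, of irreducible $(\mathfrak g,K)$-modules. This proves (a). ∎
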